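\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\mbf}[1]{\mathbf{#1}}
\newcommand{\mbb}[1]{\mathbb{#1}}
\newcommand{\sg}[1]{\langle #1\rangle}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\title{On the least density and the number of bases for perfect lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A lattice is perfect if no nonzero quadratic form vanishes on all of its minimal vectors.
Every locally densest lattice packing of spheres is perfect, and a conjecture going back to Coxeter (1951) asserts that the root lattice $A_n$ is the least dense perfect lattice of dimension $n$.
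We prove this conjecture for every $n$, and we show that $A_n$ is the only minimizer up to similarity.
The proof rests on an extremal theorem for matroids: over any field, a set of vectors in dimension $n$ that lies on no quadric contains at least $(n+1)^{n-1}$ bases, and only the cycle matroid of the complete graph attains this number.
\end{abstract}

\section{Introduction}\label{secIntro}

Given a lattice $\Lambda\subseteq\mbb{R}^n$ of rank $n$, let $\min\Lambda$ be the least squared length of a nonzero vector of $\Lambda$, and let $\det\Lambda$ be the Gram determinant of a basis of $\Lambda$.
The density of the associated sphere packing is an increasing function of the {\bf Hermite invariant}
\[
\gamma(\Lambda):=\frac{\min\Lambda}{(\det\Lambda)^{1/n}}.
\]
The vectors of squared length $\min\Lambda$ are the {\bf minimal vectors}.
The lattice is {\bf perfect} if the matrices $\mbf{v}\mbf{v}^\top$, with $\mbf{v}$ minimal, span the space of symmetric $n\times n$ matrices.
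Korkine and Zolotareff~\cite{KZ} prove that every local maximum of $\gamma$ is perfect, and Voronoi~\cite{Vor} gives an algorithm that lists the finitely many perfect lattices of a given dimension up to similarity.
The best lattice on this list solves the lattice packing problem.
This paper is about the worst one.

\begin{problem}\label{probLeast}
For a positive integer $n$, what is the least Hermite invariant of a perfect lattice of dimension $n$?
\end{problem}

The root lattice $A_n:=\{\mbf{x}\in\mbb{Z}^{n+1}:\sum_i x_i=0\}$ is perfect, with minimum $2$ and determinant $n+1$.
A conjecture attributed to Coxeter~\cite{Cox} states that $A_n$ answers Problem~\ref{probLeast}; see~\cite{Mar} for background and~\cite{AS} for numerical experiments.
The conjecture can be tested against the complete lists of perfect lattices.
These are due to Korkine and Zolotareff~\cite{KZ} for $n\le5$, Barnes~\cite{Bar57} for $n=6$, Jaquet-Chiffelle~\cite{Jaq} for $n=7$, Dutour Sikiri\'c, Sch\"urmann, and Vallentin~\cite{DSV} for $n=8$, and Dutour Sikiri\'c and van Woerden~\cite{DW} for $n=9$.
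The last list has more than two billion entries.

To our knowledge, Problem~\ref{probLeast} has been open for every $n\ge10$.
If $\min\Lambda=2$, then Hadamard's inequality gives $\det\Lambda\le2^n$, whereas the conjecture asks for $\det\Lambda\le n+1$.
The closest result that we know in arbitrary dimension characterizes $A_n$ by subdeterminants.
The {\bf index} of $n$ independent vectors of $\Lambda$ is the index of the sublattice that they generate.

\begin{theorem}[Korkine and Zolotareff~\cite{KZ}]\label{thmKZ}
Let $\Lambda$ be a perfect lattice of dimension $n$ in which any $n$ independent minimal vectors have index $1$.
Then $\Lambda$ is similar to $A_n$.
\end{theorem}

Our main result proves Coxeter's conjecture, and it improves when the indices are large.
Let $\delta(\Lambda)\ge1$ be the least index of $n$ independent minimal vectors.

\begin{theorem}\label{main}
Let $\Lambda$ be a perfect lattice of dimension $n$ with $\min\Lambda=2$.
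Then
\[
\det\Lambda\le\frac{n+1}{\delta(\Lambda)^2}.
\]
Consequently, every perfect lattice of dimension $n$ has Hermite invariant at least $2(n+1)^{-1/n}$.
This value is attained only by the lattices similar to $A_n$.
\end{theorem}

In particular, every locally densest lattice packing is at least as dense as the $A_n$ packing.

We derive Theorem~\ref{main} from a statement about matroids in which no metric appears.
Call a finite family of vectors over a field {\bf perfect} if the matrices $\mbf{v}\mbf{v}^\top$ span the symmetric matrices.
Call it a {\bf clique} if, for some basis $\mbf{x}_1,\dotsc,\mbf{x}_n$, it consists of one nonzero multiple of each $\mbf{x}_i$ and one nonzero multiple of each $\mbf{x}_i-\mbf{x}_j$ with $i<j$.
A clique is perfect and represents the cycle matroid $M(K_{n+1})$, so it has $(n+1)^{n-1}$ bases by Cayley's formula.
Our second result says that every other perfect family has more.

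\begin{theorem}\label{thmBases}
Let $E$ be a perfect family of nonzero vectors in a vector space of dimension $n\ge1$ over any field.
Then $E$ contains at least $(n+1)^{n-1}$ bases, with equality if and only if $E$ is a clique.
\end{theorem}

Our method has parallels in the work of Paat, Stallknecht, Walsh, and Xu~\cite{PSWX}, who extend Heller's column bound for unimodular matrices~\cite{Hel} to matrices with bounded subdeterminants.
They control what is lost when one element is contracted.
Large spikes are forbidden in their setting, and this forces the lost elements to be nearly independent for a typical contraction.
They then restrict the single-element extensions of a clique, and show that after a small contraction the elements outside a spanning clique become loops or become parallel to the edges of a star.

Subdeterminants are unbounded in our setting, so the theorems of~\cite{PSWX} do not apply, but perfection supplies exact versions of both steps.
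The main new point is Proposition~\ref{propSpike}: the elements that become redundant when a vector is contracted can be chosen to form a basis of the quotient.
This allows a classical recursion for labelled forests to be run inside an arbitrary perfect family.

Section~\ref{secExcluded} contains this argument and proves the inequality in Theorem~\ref{thmBases}.
Section~\ref{secClique} recognizes a clique from its contractions.
Section~\ref{secMain} completes the proofs of both theorems, and Section~\ref{secFuture} lists two questions.

\medskip
\noindent{\bf Notation and definitions.}
Vectors and matrices are set in bold.
We write $\mbf{I}$ for an identity matrix, $\mbf{J}$ for an all-ones matrix, and $\sg{X}$ for the linear span of $X$.
The columns of $\mbf{D}_n$ are the differences $\mbf{e}_i-\mbf{e}_j$ of unit vectors, for $1\le i<j\le n$.
Families of vectors are indexed, so two elements remain distinct even if their images in a quotient space agree.

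For a finite-dimensional vector space $V$, let $\Sym(V)\subseteq V\otimes V$ be the space of symmetric tensors, and set
\[
\mbf{v}^2:=\mbf{v}\otimes\mbf{v},\qquad \mbf{u}\circ\mbf{v}:=\mbf{u}\otimes\mbf{v}+\mbf{v}\otimes\mbf{u}.
\]
In coordinates, the {\bf square} $\mbf{v}^2$ is the matrix $\mbf{v}\mbf{v}^\top$.
Let $F\subseteq V$ be a subspace of dimension $a$ and codimension $k$.
Then $\Sym(F)$ is a subspace of $\Sym(V)$ of codimension
\[
d(a,k):=\binom{a+k+1}{2}-\binom{a+1}{2}.
\]
A finite family $E$ in $V$ is {\bf $F$-perfect} if its squares span $\Sym(V)/\Sym(F)$.
This property persists when $F$ is enlarged, and for $F=0$ it is perfection.
Let $b(E,F)$ be the number of $k$-element subsets of $E$ that project to a basis of $V/F$, and set $b(E):=b(E,0)$.

Matroid terminology follows~\cite{Oxl}.
If $M$ is the vector matroid of $E$ and $\mbf{f}\in E$, then the {\bf contraction} $M/\mbf{f}$ is represented by the image of $E-\mbf{f}$ in $V/\sg{\mbf{f}}$.
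{\bf Lines} and {\bf planes} are flats of rank two and three.
In a simple matroid, a line is {\bf long} if it has at least three elements.

\section{Forbidden structures in perfect families}\label{secExcluded}

We first exclude spikes, in a linear-algebraic form.
We then use this to count bases, and we read off from the count which extensions of a clique are possible in the case of equality.

\subsection{Spikes}

A {\bf spike} with {\bf tip} $\mbf{f}$ is a union of three-element lines through $\mbf{f}$ whose images form a circuit after $\mbf{f}$ is contracted.
If $\mbf{f}$ is the tip of no spike, then choosing one further element from each long line through $\mbf{f}$ gives an independent set of the contraction.
A perfect family need not have any long lines.
The next proposition finds an independent set that plays the same role nonetheless.

\begin{proposition}\label{propSpike}
Let $F$ be a subspace of $V$, and let $\mbf{f}\in F$ be nonzero.
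Let $E$ be a family whose squares form a basis of $\Sym(V)/\Sym(F)$.
Then there is a set $B\subseteq E$ such that
\begin{enumerate}
\item[(1)] $B$ projects to a basis of $V/F$, and
\item[(2)] the image of $E-B$ in $V/\sg{\mbf{f}}$ is $F/\sg{\mbf{f}}$-perfect.
\end{enumerate}
\end{proposition}

\begin{proof}
If $F=V$, take $B=\varnothing$.
Otherwise, choose $\mbf{u}_1,\dotsc,\mbf{u}_k\in V$ that project to a basis of $V/F$.
By hypothesis there are scalars $c_{\mbf{v},i}$ such that
\begin{equation}\label{eqExpand}
\mbf{f}\circ\mbf{u}_i\equiv\sum_{\mbf{v}\in E}c_{\mbf{v},i}\,\mbf{v}^2\pmod{\Sym(F)}\qquad(i=1,\dotsc,k).
\end{equation}

Choose a linear form $\varphi$ on $V$ with $\varphi(\mbf{f})=1$, and consider the linear map
\[
V\otimes V\to V/F,\qquad \mbf{x}\otimes\mbf{y}\mapsto\varphi(\mbf{x})\,\mbf{y}+F.
\]
It vanishes on $\Sym(F)$ and sends $\mbf{v}^2$ to $\varphi(\mbf{v})\mbf{v}+F$.
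Since $\mbf{f}\in F$, it sends $\mbf{f}\circ\mbf{u}_i$ to $\mbf{u}_i+F$.
Applying it to~\eqref{eqExpand} gives
\begin{equation}\label{eqIdentity}
\mbf{u}_i\equiv\sum_{\mbf{v}\in E}c_{\mbf{v},i}\,\varphi(\mbf{v})\,\mbf{v}\pmod{F}\qquad(i=1,\dotsc,k).
\end{equation}

Let $\mbf{C}$ be the $E\times k$ matrix with entries $c_{\mbf{v},i}$.
Let $\mbf{P}$ be the $k\times E$ matrix whose column $\mbf{v}$ lists the coordinates of $\varphi(\mbf{v})\mbf{v}+F$ in the chosen basis of $V/F$.
Equation~\eqref{eqIdentity} says that $\mbf{P}\mbf{C}=\mbf{I}$.
By the Cauchy--Binet formula, there is a $k$-element set $B\subseteq E$ that indexes both independent columns of $\mbf{P}$ and independent rows of $\mbf{C}$.

The independence of the columns gives (1).
The independence of the rows allows us to solve the $k$ congruences~\eqref{eqExpand} for the $k$ squares $\mbf{v}^2$ with $\mbf{v}\in B$.
Hence $\Sym(V)$ is spanned by $\Sym(F)$, the tensors $\mbf{f}\circ\mbf{u}_i$, and the squares of $E-B$.
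The natural map $\Sym(V)\to\Sym(V/\sg{\mbf{f}})$ is surjective.
It kills each $\mbf{f}\circ\mbf{u}_i$, takes $\Sym(F)$ into $\Sym(F/\sg{\mbf{f}})$, and takes the square of a vector to the square of its image.
This gives (2).
\end{proof}

To see the connection with spikes, suppose that the squares of $E$ form a basis of $\Sym(V)$, where $\dim V=n$.
Apply the proposition to $E-\mbf{f}$ and $F=\sg{\mbf{f}}$ for some $\mbf{f}\in E$.
The $\binom{n}{2}$ elements of $E-\mbf{f}-B$ have independent squares in the quotient, so no two of them become parallel.
Thus every long line through $\mbf{f}$ meets $B$.
As $B$ is independent in the quotient, $\mbf{f}$ is not the tip of a spike.

\subsection{Rooted Forests}

For integers $a,k\ge0$, set
\[
t(a,k):=(a+1)(a+k+1)^{k-1}.
\]
This is the number of forests on $a+k+1$ labelled vertices in which each component contains exactly one of $a+1$ prescribed roots.
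For $a\ge1$ we have
\begin{equation}\label{eqForest}
t(a,k)=\sum_{j=0}^{k}\binom{k}{j}\,t(a-1+j,\,k-j).
\end{equation}
This is the recursion in the proof of Cayley's formula by Riordan and R\'enyi (see~\cite{AZ}), in which one root is deleted and its $j$ neighbors become roots.
To check it directly, put $m:=a+k$.
The right-hand side is
\[
\frac1m\sum_{j=0}^k\binom{k}{j}(a+j)\,m^{k-j}
=\frac{a(m+1)^k+k(m+1)^{k-1}}{m}
=(a+1)(m+1)^{k-1}.
\]
In the next proof, the set $B$ from Proposition~\ref{propSpike} takes the place of the edges joining the deleted root to the non-roots.

\begin{proposition}\label{propCount}
Let $F\subseteq V$ have dimension $a$ and codimension $k$, and let $E$ be $F$-perfect.
Then $b(E,F)\ge t(a,k)$.
If equality holds, then exactly $d(a,k)$ elements of $E$ lie outside $F$.
\end{proposition}

\begin{proof}
We prove the inequality by induction on the pair $(\dim V,k)$, ordered lexicographically.
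If $k=0$, then both sides equal $1$.
Assume that $k\ge1$.

Consider $a=0$.
Then $E$ has at least $\binom{k+1}{2}$ nonzero elements.
For each such element $\mbf{f}$, the family $E$ is $\sg{\mbf{f}}$-perfect, and $b(E,\sg{\mbf{f}})$ is the number of bases that contain $\mbf{f}$.
The subspace $\sg{\mbf{f}}$ has codimension $k-1$, so induction gives
\begin{equation}\label{eqAverage}
k\cdot b(E)=\sum_{\mbf{f}\in E,\ \mbf{f}\ne\mbf{0}}b(E,\sg{\mbf{f}})\ \ge\ \binom{k+1}{2}\,t(1,k-1)=k\cdot t(0,k).
\end{equation}

Consider $a\ge1$.
Deleting elements does not increase $b(E,F)$, so we may assume that the squares of $E$ form a basis of $\Sym(V)/\Sym(F)$.
Choose a nonzero $\mbf{f}\in F$, take $B$ from Proposition~\ref{propSpike}, and let $E'$ be the image of $E-B$ in $V':=V/\sg{\mbf{f}}$.
For $X\subseteq B$, let $F_X$ be the image of $F+\sg{X}$ in $V'$.

Since $B$ is a basis of $V/F$, the subspace $F_X$ has dimension $a-1+|X|$ and codimension $k-|X|$.
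For $Y\subseteq E-B$, the set $X\cup Y$ is a basis of $V/F$ if and only if $Y$ is a basis of $V/(F+\sg{X})\cong V'/F_X$.
Sorting the bases of $V/F$ by their intersection with $B$, we obtain
\begin{equation}\label{eqSplit}
b(E,F)=\sum_{X\subseteq B}b(E',F_X).
\end{equation}
Each $F_X$ contains $F/\sg{\mbf{f}}$, so $E'$ is $F_X$-perfect.
As $\dim V'<\dim V$, induction gives
\begin{equation}\label{eqTerm}
b(E',F_X)\ge t(a-1+|X|,\,k-|X|).
\end{equation}
The inequality $b(E,F)\ge t(a,k)$ now follows from~\eqref{eqForest}.

For the last assertion, let $E$ again be any $F$-perfect family.
Choose $E_0\subseteq E$ whose squares form a basis of $\Sym(V)/\Sym(F)$.
It has $d(a,k)$ elements, all outside $F$, and it spans $V/F$ because $b(E_0,F)\ge1$.
Any element of $E-E_0$ outside $F$ therefore extends to a basis of $V/F$ within $E$.
If there is such an element, then $b(E,F)>b(E_0,F)\ge t(a,k)$.
\end{proof}

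Proposition~\ref{propCount} is tight for all $a$ and $k$: take a clique, and let $F$ be spanned by the edges of a complete subgraph on $a+1$ vertices.

\subsection{Extensions of a Clique}

We identify the elements of a clique in dimension $r$ with the edges of $K_{r+1}$.
The case of equality in Proposition~\ref{propCount} shows that a vector which adds as few bases as possible to a clique is parallel to an edge.
We need this for a whole basis of added vectors.

\begin{proposition}\label{propExtension}
Let $Q$ be a clique in a space $W$ of dimension $r\ge1$, and let $B$ be a basis of $W$.
Suppose that $b(Q,\sg{X})=t(|X|,r-|X|)$ for every $X\subseteq B$.
Then the vectors of $B$ are parallel to the edges of a spanning star of $K_{r+1}$.
\end{proposition}

\begin{proof}
Let $X\subseteq B$ have $j$ elements.
The clique $Q$ is perfect, and hence $\sg{X}$-perfect.
By Proposition~\ref{propCount}, the number of edges in $\sg{X}$ is
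\[
\binom{r+1}{2}-d(j,r-j)=\binom{j+1}{2}.
\]
For $j=1$, this says that each vector of $B$ is parallel to an edge.
For $j=2$, it says that any two of these edges span a third edge, so they share a vertex.
Pairwise adjacent edges form a star or a triangle.
Ours are $r$ independent edges, so they form a spanning star.
\end{proof}

\section{The Spanning Clique Case}\label{secClique}

We now treat families in which every contraction consists of a spanning clique and a parallel copy of a star.
Let $K_n^+$ be the multigraph obtained from $K_n$ by doubling each edge at one vertex, called the {\bf center}.
This is the graph obtained from $K_{n+1}$ by contracting an edge.

\begin{proposition}\label{propClique}
Let $E$ be a spanning family of nonzero vectors in a space of dimension $n\ge3$, with vector matroid $M$.
If $M/\mbf{f}\cong M(K_n^+)$ for every $\mbf{f}\in E$, then $E$ is a clique.
\end{proposition}

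\begin{proof}
The matroid $M(K_n^+)$ has no loops, and its parallel classes have size at most two.
So $M$ is simple and its lines have at most three elements.
The long lines through an element correspond to the doubled edges of its contraction.

\begin{claim}\label{claimPlanes}
Two long lines of $M$ with a common element span a plane with exactly six elements.
Each element of a six-element plane lies on exactly two long lines of that plane.
\end{claim}

\begin{proof}[Proof of Claim]
Two doubled edges of $K_n^+$ span a triangle through the center, which is a rank-two flat with five elements.
This proves the first statement.
Every other rank-two flat of $M(K_n^+)$ has at most three elements.
Contracting any element of a six-element plane leaves a rank-two flat with five elements, which therefore contains exactly two doubled edges.
This proves the second statement.
\renewcommand{\qedsymbol}{$\diamond$}
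\end{proof}

Fix $\mbf{f}\in E$, and label the vertices of $K_n^+$ by $0,\dotsc,n-1$, with center $0$.
Let $\mbf{p}_i$ and $\mbf{p}_i'$ be the two elements of $M/\mbf{f}$ that join $0$ to $i$.
For $1\le i<j\le n-1$, let $\mbf{q}_{ij}$ be the element that joins $i$ to $j$.

The set $\{\mbf{f},\mbf{p}_i,\mbf{p}_i',\mbf{p}_j,\mbf{p}_j',\mbf{q}_{ij}\}$ is a plane of $M$, so it contains two long lines through $\mbf{q}_{ij}$ by Claim~\ref{claimPlanes}.
Neither line contains $\mbf{f}$, because the edge $ij$ is not doubled.
Hence these two lines match $\{\mbf{p}_i,\mbf{p}_i'\}$ with $\{\mbf{p}_j,\mbf{p}_j'\}$.
After exchanging the names $\mbf{p}_j$ and $\mbf{p}_j'$ where necessary, we may assume that $\{\mbf{p}_1,\mbf{p}_j,\mbf{q}_{1j}\}$ is a line for every $j\ge2$.

Let $2\le i<j\le n-1$.
By Claim~\ref{claimPlanes}, the lines $\{\mbf{p}_1,\mbf{p}_i,\mbf{q}_{1i}\}$ and $\{\mbf{p}_1,\mbf{p}_j,\mbf{q}_{1j}\}$ span a six-element plane $\Pi$.
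The elements $\mbf{p}_1,\mbf{p}_i,\mbf{p}_j$ are independent in $M/\mbf{f}$, so $\mbf{f}\notin\Pi$ and $(M/\mbf{f})|\Pi=M|\Pi$.
The six elements of $\Pi$ therefore join six different pairs of vertices in $\{0,1,i,j\}$, and in particular $\mbf{q}_{ij}\in\Pi$.
The subset $\{\mbf{p}_i,\mbf{p}_j,\mbf{q}_{ij}\}$ of $\Pi$ is a triangle in $M/\mbf{f}$, so it is a line of $M$.

We have shown that $\{\mbf{p}_i,\mbf{p}_j,\mbf{q}_{ij}\}$ and $\{\mbf{p}_i',\mbf{p}_j',\mbf{q}_{ij}\}$ are lines whenever $1\le i<j\le n-1$.
The vectors $\mbf{f},\mbf{p}_1,\dotsc,\mbf{p}_{n-1}$ form a basis.
Since $\{\mbf{f},\mbf{p}_i,\mbf{p}_i'\}$ is a circuit, we can rescale $\mbf{p}_i$ and $\mbf{p}_i'$ so that $\mbf{p}_i'=\mbf{p}_i-\mbf{f}$.
Then
\[
\mbf{q}_{ij}\in\sg{\mbf{p}_i,\mbf{p}_j}\cap\sg{\mbf{p}_i-\mbf{f},\,\mbf{p}_j-\mbf{f}}=\sg{\mbf{p}_i-\mbf{p}_j},
\]
so $E$ is a clique.
\end{proof}

\section{The Proof of Theorem~\ref{main}}\label{secMain}

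We first finish the count of bases.

\begin{proof}[Proof of Theorem~\ref{thmBases}]
Proposition~\ref{propCount} with $F=0$ gives $b(E)\ge t(0,n)=(n+1)^{n-1}$, and cliques attain this bound.
Suppose that $b(E)=(n+1)^{n-1}$.
We show by induction on $n$ that $E$ is a clique.

By Proposition~\ref{propCount} we have $|E|=\binom{n+1}{2}$.
So the squares of $E$ form a basis of $\Sym(V)$, and no two elements of $E$ are parallel.
For $n\le2$ this means that $E$ is a single vector, or three pairwise non-parallel vectors in a plane.
In both cases $E$ is a clique.

Let $n\ge3$ and $\mbf{f}\in E$.
Equality holds in~\eqref{eqAverage}, so
\[
b(E-\mbf{f},\sg{\mbf{f}})=b(E,\sg{\mbf{f}})=t(1,n-1).
\]
The squares of $E-\mbf{f}$ form a basis of $\Sym(V)/\Sym(\sg{\mbf{f}})$.
Apply Proposition~\ref{propSpike} to $E-\mbf{f}$ and $F=\sg{\mbf{f}}$ to obtain $B$, and let $E'$ be the image of $E-\mbf{f}-B$ in $V/\sg{\mbf{f}}$.
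Comparing~\eqref{eqSplit} with~\eqref{eqForest} shows that each inequality~\eqref{eqTerm} is an equality.
Regarding $B$ as a basis of $V/\sg{\mbf{f}}$, we thus have
\[
b(E',\sg{X})=t(|X|,\,n-1-|X|)\qquad\text{for all }X\subseteq B.
\]
The family $E'$ is perfect and its vectors are nonzero.
The case $X=\varnothing$ and the inductive hypothesis show that $E'$ is a clique.
By Proposition~\ref{propExtension}, the vectors of $B$ are parallel to the edges of a spanning star of this clique.
Hence the vector matroid $M$ of $E$ satisfies $M/\mbf{f}\cong M(K_n^+)$.
This holds for every $\mbf{f}\in E$, so $E$ is a clique by Proposition~\ref{propClique}.
\end{proof}

Vectors of bounded length that form many bases must form a basis of small volume.
We make this precise by combining the Cauchy--Binet formula with the inequality of arithmetic and geometric means, as Grimmett~\cite{Gri} does to bound the number of spanning trees of a graph.
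The resulting statement does not require the vectors to lie in a lattice.

\begin{theorem}\label{thmVolume}
Let $E$ be a perfect family of $\binom{n+1}{2}$ vectors in $\mbb{R}^n$ whose average squared length is $2$.
Let $g$ be the least Gram determinant of a basis of $\mbb{R}^n$ contained in $E$.
Then $g\le n+1$.
If $g=n+1$, then up to signs $E$ consists of the vectors $\mbf{x}_i$ and $\mbf{x}_i-\mbf{x}_j$ $(i<j)$ for a basis $\mbf{x}_1,\dotsc,\mbf{x}_n$ with Gram matrix $\mbf{I}+\mbf{J}$.
\end{theorem}

\begin{proof}
The squares of $E$ are independent, so its vectors are nonzero.
Let $\mbf{A}$ be the matrix with columns $E$, and let $\mbf{A}[B]$ be the submatrix with columns $B$.
The positive semidefinite matrix $\mbf{A}\mbf{A}^\top$ has trace $2|E|=n(n+1)$.
By Theorem~\ref{thmBases},
\begin{equation}\label{eqChain}
(n+1)^{n-1}g\ \le\ b(E)\,g\ \le\sum_{\substack{B\subseteq E\\|B|=n}}(\det\mbf{A}[B])^2
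=\det(\mbf{A}\mbf{A}^\top)\ \le\ \Big(\frac{\tr\mbf{A}\mbf{A}^\top}{n}\Big)^{n}=(n+1)^n.
\end{equation}
Hence $g\le n+1$.

Suppose that $g=n+1$, so that all three inequalities in~\eqref{eqChain} are equalities.
Then $E$ is a clique, all bases in $E$ have the same absolute determinant, and $\mbf{A}\mbf{A}^\top=(n+1)\mbf{I}$.

Since $E$ is a clique, there is an invertible matrix $\mbf{X}$ such that $\mbf{A}$ arises from $\mbf{X}[\,\mbf{I}\ \ \mbf{D}_n\,]$ by multiplying the column of each edge $e$ by a scalar $\lambda_e\ne0$.
The nonzero maximal minors of $[\,\mbf{I}\ \ \mbf{D}_n\,]$ are $\pm1$.
So $\prod_{e\in T}|\lambda_e|$ is the same for all spanning trees $T$ of $K_{n+1}$.
Two adjacent edges lie in a triangle, and hence form the symmetric difference of two spanning trees.
It follows that all $|\lambda_e|$ are equal, and after rescaling $\mbf{X}$ we may assume that they equal $1$.
Then
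\[
(n+1)\mbf{I}=\mbf{A}\mbf{A}^\top=\mbf{X}\big((n+1)\mbf{I}-\mbf{J}\big)\mbf{X}^\top .
\]
As $\big((n+1)\mbf{I}-\mbf{J}\big)(\mbf{I}+\mbf{J})=(n+1)\mbf{I}$, this gives $\mbf{X}^\top\mbf{X}=\mbf{I}+\mbf{J}$.
The columns of $\mbf{X}$ are the required basis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Since $\Lambda$ is perfect, it has a set $E$ of $\binom{n+1}{2}$ minimal vectors whose squares form a basis of the symmetric matrices.
Any $n$ independent vectors of $\Lambda$ with index $m$ have Gram determinant $m^2\det\Lambda$.
Theorem~\ref{thmVolume} therefore gives
\[
\delta(\Lambda)^2\det\Lambda\le g\le n+1.
\]
The Hermite invariant is unchanged by scaling, so the bound on $\gamma$ follows.

If $\gamma(\Lambda)=2(n+1)^{-1/n}$, then $\det\Lambda=n+1$, and so $g=n+1$.
By Theorem~\ref{thmVolume}, there are $n$ vectors of $\Lambda$ with Gram matrix $\mbf{I}+\mbf{J}$.
This matrix has determinant $n+1$, so these vectors generate $\Lambda$.
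It is also the Gram matrix of the basis $\mbf{e}_1-\mbf{e}_{n+1},\dotsc,\mbf{e}_n-\mbf{e}_{n+1}$ of $A_n$.
Hence $\Lambda$ is isometric to $A_n$.
\end{proof}

The dependence on $\delta(\Lambda)$ in Theorem~\ref{main} is best possible for every value of the index.
Let $m\ge2$ divide $n+1$.
Coxeter's lattice $A_n^m$ is the lattice between $A_n$ and its dual that contains $A_n$ with index $m$~\cite{Cox}.
Its vectors outside $A_n$ have squared length at least $(m-1)(n+1)/m^2$.
Once this exceeds $2$, its minimal vectors are those of $A_n$.
It is then perfect, with $\delta(A_n^m)=m$ and determinant $(n+1)/m^2$.

\section{Future Work}\label{secFuture}

Theorem~\ref{main} leaves open how isolated $A_n$ is among perfect lattices.

\begin{problem}\label{probGap}
Is there a constant $c<1$ such that every perfect lattice of dimension $n$ and minimum $2$, other than $A_n$, has determinant at most $c(n+1)$?
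\end{problem}

Theorem~\ref{main} gives $c=1/4$ for lattices with no basis of minimal vectors.
That constant fails in general, even for large $n$, as a construction in the style of Barnes~\cite{Bar59} shows.
For $n\ge5$, take $n+1$ unit vectors that are mutually orthogonal, except for three disjoint pairs $\mbf{a}_i,\mbf{a}_i'$ with inner product $-1/2$.
Their integer combinations with coefficient sum zero form a lattice of minimum $2$ and determinant $\frac{27}{64}(n+7)$.
Its minimal vectors include the differences of orthogonal generators and the three vectors $\mbf{a}_i+\mbf{a}_i'-\mbf{a}_j-\mbf{a}_j'$, and these form a perfect family.

Theorem~\ref{thmVolume} is an analogue of Hadamard's inequality, with perfect families in place of bases.
Hadamard's inequality involves the product of the lengths, which suggests a sharper form.

\begin{problem}\label{probMean}
Does the bound $g\le n+1$ in Theorem~\ref{thmVolume} hold when the geometric mean of the squared lengths is $2$?
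\end{problem}

A weighted version of Theorem~\ref{thmBases} would suffice, namely that $\sum_B\prod_{\mbf{v}\in B}w_{\mbf{v}}\ge(n+1)^{n-1}$ for all positive weights $w_{\mbf{v}}$ with product $1$, where $B$ runs over the bases in $E$.

\end{document}
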